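\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{df}[subsection]{Definition}
\newtheorem{const}[subsection]{Construction}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
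\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Rig}{\mathrm{Rig}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DA}{\mathrm{DA}}
\newcommand{\RigDA}{\mathrm{RigDA}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[The semistable $p$-adic variational Hodge conjecture]{The semistable $p$-adic variational Hodge conjecture\\ for varieties of abelian type}
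\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a $p$-adic description of the Hodge classes on abelian varieties, products of K3 surfaces, and other varieties of abelian type, with no hypothesis on their reduction. Over a finite extension of $\Q_p$, they are exactly the de Rham classes which come from rigid analytic motivic cohomology and lie in the Hodge filtration. For a projective semistable model, it follows that the image of continuous $K$-theory is the space of Hodge classes, so that the $p$-adic variational Hodge conjecture is equivalent to the Hodge conjecture for the generic fiber. As an application, we prove the $p$-adic variational Hodge conjecture in all codimensions for every regular model of a product of K3 surfaces, of a hyper-K\"ahler variety of Kummer type, or of an abelian variety of dimension at most five.
\end{abstract}
\maketitle

\section{Introduction}

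Let $\cO_K$ be a complete discrete valuation ring with fraction field $K$ of characteristic $0$ and perfect residue field $k$ of characteristic $p$. Let $\cX$ be a projective semistable $\cO_K$-scheme with generic fiber $X$. Restriction to the special fiber factors as
\begin{equation}\label{eq:factor}
K_0(\cX;\Q)\longrightarrow K_0^{\cts}(\cX;\Q)\longrightarrow K_0(\cX_k;\Q).
\end{equation}
The second map is now understood. A class $x\in K_0(\cX_k;\Q)$ has a Hyodo--Kato Chern character $\ch(x)\in\bigoplus_i H^{2i}_{\dR}(X/K)$, and $x$ lifts to continuous $K$-theory if and only if
\begin{equation}\label{eq:hodgecond}
\ch(x)\in\bigoplus\nolimits_i \Fil^iH^{2i}_{\dR}(X/K).
\end{equation}
In good reduction this is due to Bloch--Esnault--Kerz \cite{BEK}, Beilinson \cite{Bei} and Antieau--Mathew--Morrow--Nikolaus \cite{AMMN}. The semistable case is a theorem of Binda--Lundemo--Merici--Park \cite[Theorem B]{BLMP}.

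These results form the deformation half of the \emph{$p$-adic variational Hodge conjecture}, which goes back to Fontaine and Messing in good reduction; see \cite[Conjecture 1.2]{BEK} and \cite{Eme}. The conjecture predicts that if \eqref{eq:hodgecond} holds, then $\ch(x)$ is the Chern character of a class in $K_0(\cX;\Q)$. The other half, algebraization, concerns the first map in \eqref{eq:factor}. For line bundles it follows from Grothendieck's existence theorem, and one obtains the theorems of Berthelot--Ogus \cite{BO} and Yamashita \cite{Yam}. In higher codimension no existence theorem is available, and it is not even clear that $\ch(x)$ is rational in Betti cohomology. We settle this for varieties of abelian type.

\subsection{A $p$-adic description of Hodge classes}
Our main result makes no reference to a model. Let $K$ be any complete nonarchimedean extension of $\Q_p$, and let $X$ be smooth and projective over $K$. We write $\Rig^i(X)\subset H^{2i}_{\dR}(X/K)$ for the image of the motivic cohomology of the rigid space $X^{\an}$ in degree $2i$ and weight $i$, and we call its elements \emph{rigid classes}. This is a $\Q$-vector space. If $K$ is discretely valued and $\cX$ is a regular proper model, the rigid classes are precisely the Chern characters of elements of $K_0(\cX_k;\Q)$ (Proposition \ref{prop:model}). We write $\Hdg^i(X)\subset H^{2i}_{\dR}(X/K)$ for the space of absolute Hodge classes (Definition \ref{df:hodge}).

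We say that $X$ is \emph{of abelian type} if, over a finite extension of $K$, there are abelian varieties $A_1,\dots,A_n$ and algebraic correspondences, of arbitrary degrees, which induce an injection $H^*_{\dR}(X)\to\bigoplus_jH^*_{\dR}(A_j)$. This class is closed under products. It contains curves and abelian varieties, and it contains all K3 surfaces because the Kuga--Satake correspondence is algebraic \cite{OAI3}.

\begin{thmalpha}[See Theorems \ref{thm:inclusion} and \ref{thm:converse}]\label{thm:A}
Let $X$ be of abelian type over $K$. Then
\[
\Rig^i(X)\cap\Fil^iH^{2i}_{\dR}(X/K)\subset\Hdg^i(X)
\]
for all $i$. Equality holds if $K$ is a finite extension of $\Q_p$.
\end{thmalpha}

Thus $\Rig^i(X)$ plays the role of rational Betti cohomology in the definition of a Hodge class. The search for such a rational structure goes back to Andr\'e's $p$-adic Betti lattices \cite{An90} and to Raskind's conjecture for totally degenerate varieties \cite{Ras}. In good reduction it underlies the $p$-adic periods of Ancona--Fr\u{a}\c{t}il\u{a} \cite{AF}. One cannot pass to $\Q_p$-coefficients, even for divisors on abelian varieties; see \cite{GLi}.

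\subsection{Algebraization}
For a regular proper model which is not semistable, $\ch$ is defined in Construction \ref{const:ch}.

\begin{thmalpha}[See Theorem \ref{thm:B2}]\label{thm:B}
Let $K$ be discretely valued. Let $\cX$ be a regular proper flat $\cO_K$-scheme whose generic fiber $X$ is of abelian type and satisfies the Hodge conjecture. Then $x\in K_0(\cX_k;\Q)$ satisfies \eqref{eq:hodgecond} if and only if $\ch(x)$ is the Chern character of a class in $K_0(\cX;\Q)$. This applies when $X_{\bar K}$ is
\begin{enumerate}[\upshape(a)]
\item a product of finitely many K3 surfaces;
\item a power of a hyper-K\"ahler variety of generalized Kummer type;
\item an abelian variety of dimension at most five.
\end{enumerate}
\end{thmalpha}

The appeal to the Hodge conjecture cannot be avoided. Suppose that $K/\Q_p$ is finite and that $\cX$ is projective and semistable, with $X$ of abelian type. By Theorem \ref{thm:A} and \cite{BLMP}, the image of $K_0^{\cts}(\cX;\Q)$ in de Rham cohomology is exactly $\bigoplus_i\Hdg^i(X)$. The $p$-adic variational Hodge conjecture for $\cX$ is therefore \emph{equivalent} to the algebraicity of these classes. We prove nothing about algebraization for varieties which are not of abelian type.

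\subsection{Lifting the class itself}
The conjecture only asks for a lift of $\ch(x)$. Over a local field we can lift $x$.

\begin{thmalpha}[See Theorem \ref{thm:C2}]\label{thm:C}
In Theorem \ref{thm:B}, assume moreover that $K/\Q_p$ is finite and that the Chow motive of $X_{\bar K}$ is a summand of a sum of Tate twists of motives of abelian varieties. Then $x\in K_0(\cX_k;\Q)$ lifts to $K_0(\cX;\Q)$ if and only if it satisfies \eqref{eq:hodgecond}.
\end{thmalpha}

For example, for a projective semistable model of an abelian variety of dimension at most five, or of a product of Kummer surfaces, the first two groups in \eqref{eq:factor} have the same image in the third.

\subsection{The method}
The proof of Theorem \ref{thm:A} moves a class twice within the locus where it stays in the Hodge filtration. Being a Hodge class is preserved along the way, by a rigid analytic form of Deligne's Principle B (Lemma \ref{lem:continuation}).

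The first move, in Section \ref{sec:bad}, removes the bad reduction. We contract the Raynaud uniformization of an abelian variety $A$ along a disc, arriving at a product $B\times E^r$ in which $B$ has good reduction and $E$ is a Tate curve. The rigid motive is constant along the disc, although the Hodge filtration is not. The key point is that the filtrations at the parameters $s$ and $ns$ differ by an operator which fixes all rigid classes. A rigid class in the Hodge filtration at $s=1$ is therefore in the Hodge filtration everywhere.

The second move, in Section \ref{sec:good}, takes a power of $B$ to a CM abelian variety inside a $p$-adic period domain, which is connected by Gleason--Louren\c{c}o \cite{GL}. The construction of the CM point is modeled on the CM lifting theorems of Kisin \cite{Kis} and Kisin--Madapusi Pera--Shin \cite{KMS}, and the use of an auxiliary totally real field is borrowed from Kisin--Zhou \cite{KZ}. In those works a Shimura datum is given in advance. Here there is none, and the rational structure comes from cycles in characteristic $p$.

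We rely on several recent preprints. The inclusion in Theorem \ref{thm:A} uses the Hodge conjecture for CM abelian varieties \cite{OAI1}. The equality also uses the resulting algebraicity of specialized Hodge classes \cite{OAI2}. Our treatment of rigid motives rests on \cite{AGV} and \cite{BGV}.

\subsection{Notation}
Motives and Chow groups have rational coefficients. We write $C=\C_p$, $\F=\bar{\F}_p$ and $L=W(\F)[1/p]\subset C$, and we fix an abstract isomorphism $C\cong\C$. We write $M(-)$ for homological and $h(-)$ for cohomological motives. Tate twists are suppressed in de Rham and crystalline cohomology. For smooth proper $\cO_K$-schemes we identify these two theories by the Berthelot--Ogus isomorphism, which is compatible with specialization of cycles.

\section{Rigid classes}\label{sec:rigid}

\subsection{Rigid motives}\label{ss:motives}
Let $K$ be a complete nonarchimedean extension of $\Q_p$, and let $\RigDA(K)$ be the category of \'etale rigid analytic motives \cite{AGV}. It satisfies \'etale descent and invariance under homotopies parametrized by the closed unit disc. For a smooth rigid space $S$ we put
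\[
H^n_{\an}(S,\Q(i))=\Hom_{\RigDA(K)}(M(S),\unit(i)[n]).
\]
For a smooth variety $X$ we use the same notation for the groups of $X^{\an}$. We need the following facts.

\begin{enumerate}[(M1)]
\item There is a monoidal de Rham realization on $\RigDA(K)$ \cite{Vez}. On smooth dagger spaces it computes their de Rham cohomology, functorially and compatibly with extension of $K$. In particular it gives the usual de Rham cohomology on partially proper spaces. Its composite with analytification $\DA(K)\to\RigDA(K)$ is the algebraic de Rham realization.

\item For a formal scheme $\mathfrak X$ over $\cO_K$ there is a monoidal functor $\xi\colon\DA(\mathfrak X_k)\to\RigDA(\mathfrak X_K)$, compatible with pullback \cite[Section 3.1]{AGV}. Over the base it sends $M(\mathfrak Y_k)$ to $M(\mathfrak Y_K)$ for smooth $\mathfrak Y$, and its de Rham realization is rigid cohomology \cite{Vez}. Suppose that $K$ is discretely valued and that $\mathfrak X$ is the completion of a proper flat $\cO_K$-scheme. Then the right adjoint of $\xi$ sends $\unit$ to $i^*j_*\unit$, where $i$ and $j$ are the inclusions of the special and the generic fiber \cite[Section 3.8]{AGV}.

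\item Suppose that $\cO_K$ is the $p$-adic completion of a filtered union of finitely generated $\Z_p$-algebras $R_j$. Then $\RigDA(K)$ is the colimit of the categories $\RigDA(\widehat R_j[1/p])$, so morphisms between compact objects spread out \cite[Section 2.5]{AGV}.

\item There is a monoidal equivalence $\RigDA(C)\simeq\DA_N(\F)$ \cite{BGV}. The compact objects on the right are pairs $(M,N\colon M\to M(-1))$, and maps from $\unit$ to $(M,N)$ are maps from $\unit$ to the fiber of $N$ in $\DA(\F)$. The object $\xi(M)$ corresponds to $(M,0)$. For a Tate curve $E$, the object $h^1(E)[1]$ corresponds to the Kummer object $\cK=(\unit\oplus\unit(-1),N)$, where $N$ maps the second summand isomorphically to the twist of the first.

\item Let $K/\Q_p$ be finite. After a finite extension, any given compact motive lies in the subcategory generated by the image of $\xi$. This subcategory has a monoidal Hyodo--Kato realization in $(\varphi,N)$-modules, which becomes the de Rham realization after extending scalars to $K$ \cite{BGV}. It sends $\xi(M)$ to the rigid cohomology of $M$ with $N=0$. It sends $\cK$ to a module with $N\neq0$ and Frobenius eigenvalues $1$ and $p$.
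\end{enumerate}

By (M1) there is a map $\cl\colon H^{2i}_{\an}(X,\Q(i))\to H^{2i}_{\dR}(X/K)$ for every smooth proper $X$. Its image is $\Rig^i(X)$. Algebraic correspondences act on the source and so preserve rigid classes. By Galois descent and averaging, a class defined over $K$ which becomes rigid over a finite extension is rigid.

\begin{const}\label{const:ch}
Let $K$ be discretely valued, and let $\cX$ be a regular proper flat $\cO_K$-scheme with generic fiber $X$. Write $H^n(Y,\Q(i))=\Hom_{\DA(Y)}(\unit,\unit(i)[n])$. The Chern character identifies $\mathrm{KH}_0(Y)_\Q$ with $\bigoplus_iH^{2i}(Y,\Q(i))$ \cite{Cis,CD}. Rationally, $K$-theory agrees with $\mathrm{KH}$ on regular schemes and on $\F_p$-schemes \cite{Wei}. The functor $\xi$ therefore gives
\[
\spe\colon K_0(\cX_k;\Q)\cong\bigoplus\nolimits_iH^{2i}(\cX_k,\Q(i))\longrightarrow\bigoplus\nolimits_iH^{2i}_{\an}(X,\Q(i)).
\]
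We put $\ch=\cl\circ\spe$. If $y\in K_0(\cX;\Q)$, then $\spe(y|_{\cX_k})$ is the analytification of the motivic Chern character of $y|_X$. In particular $\ch(y|_{\cX_k})$ is the de Rham Chern character of $y$.
\end{const}

\begin{prop}\label{prop:model}
The map $\spe$ is surjective, and its kernel is contained in the image of $K_0(\cX;\Q)$.
\end{prop}

\begin{proof}
By (M2), the triangle $i^!\unit\to\unit\to i^*j_*\unit$ gives exact sequences
\[
H^{2n}_{\cX_k}(\cX,\Q(n))\to H^{2n}(\cX_k,\Q(n))\to H^{2n}_{\an}(X,\Q(n))\to H^{2n+1}_{\cX_k}(\cX,\Q(n)).
\]
The first map factors through $H^{2n}(\cX,\Q(n))$. The last group is a summand of the rational $K_{-1}$ of $\cX$ with supports in $\cX_k$, which vanishes because $\cX$ is regular.
\end{proof}

\begin{prop}\label{prop:hk}
Assume that $k$ is perfect and that $\cX$ is projective and semistable. Under the Hyodo--Kato isomorphism, $\ch$ is the Hyodo--Kato Chern character.
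\end{prop}

\begin{proof}
The group $K_0(\cX_k)$ is generated by globally generated vector bundles. So we may consider $f^*\mathcal U$, where $f\colon\cX_k\to\Gr_k$ is a map to a Grassmannian and $\mathcal U$ is the universal quotient. Let $\Theta\subset X^{\an}\times\Gr^{\an}$ be the tube of the graph of $f$, with projections $a$ and $g$. Locally over $X^{\an}$ it is a product with an open polydisc, so $a^*$ is an isomorphism on cohomology. We claim that both Chern characters of $f^*\mathcal U$ equal $(a^*)^{-1}g^*\ch_{\dR}(\mathcal U)$.

The Hyodo--Kato isomorphism factors through the log convergent cohomology of the special fiber over $\cO_K$, functorially in the special fiber \cite{Ogu}. In that theory $f^*$ is computed as $(a^*)^{-1}g^*$. On $\Gr$, the crystalline and de Rham Chern characters agree. This proves the claim for the Hyodo--Kato character.

Now let $\Theta'\subset\Theta$ be a closed tube of radius close to $1$. It is locally a product with a closed polydisc, so it has the same motive as $\Theta$. Choose a formal model of $\Theta'$ to which $a$ and $g$ extend. On its reduced special fiber we have $f\circ a=g$. By functoriality of $\xi$ we get $a^*\spe(f^*\mathcal U)=g^*\spe(\mathcal U)$ on $\Theta'$, which proves the claim for $\ch$.
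\end{proof}

\subsection{Analytic continuation of Hodge classes}
We only use the de Rham component of an absolute Hodge class.

\begin{df}\label{df:hodge}
Let $X$ be smooth and projective over a field $K$ of characteristic $0$, and let $\alpha\in\Fil^iH^{2i}_{\dR}(X/K)$. Choose a finitely generated subfield over which $X$ and $\alpha$ are defined. We call $\alpha$ a \emph{Hodge class} if it belongs to $H^{2i}(X(\C),\Q(i))$ for every complex embedding of this subfield.
\end{df}

On an abelian variety it suffices to check one embedding \cite{Del}. By a \emph{family of abelian varieties} over a rigid space we mean one which is given, on the members of an affinoid covering, by polarized abelian schemes.

\begin{lem}\label{lem:continuation}
Let $S$ be a connected smooth rigid space over a closed subfield of $C$. Let $\cA\to S$ be a family of abelian varieties, and let $\alpha$ be a horizontal section of $\Fil^i\cH^{2i}_{\dR}(\cA/S)$. If $\alpha$ is a Hodge class at one $C$-point, then it is a Hodge class at every point with values in any complete extension field.
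\end{lem}

\begin{proof}
We may assume that $S$ is affinoid and that $\cA$ is polarized. After passing to a connected finite \'etale cover, we may assume that $\cA$ has a level structure. Let $V$ be the total space of $\Fil^i\cH^{2i}_{\dR}$ over the corresponding fine moduli scheme over $\Q$. Then $(\cA,\alpha)$ defines a map $f\colon S\to V^{\an}$.

The Hodge classes in $V(\C)$ form a countable union of closed irreducible subvarieties \cite{CDK}, and this set is stable under $\mathrm{Aut}(\C)$ \cite{Del}. Its irreducible components are therefore defined over $\bar\Q$.

Let $s$ be the given point and let $v=f(s)\in V(\C)$. Let $\tilde v$ be the flat continuation of $v$. Let $J$ be the ideal of holomorphic germs on $V$ at $v$ which expresses that the tautological section equals $\tilde v$. By \cite{CDK}, the zero set of $J$ lies in finitely many of the components above. Let $W\subset V$ be the union of their Galois conjugates. It is a closed subscheme over $\Q$, and all of its field-valued points are Hodge classes. A power of the ideal of $W$ at $v$ is contained in $J$.

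The Taylor expansion of $\tilde v$ is determined algebraically by the Gauss--Manin connection. On the formal neighborhood of $s$ in $S_C$, the sections $\alpha$ and $f^*\tilde v$ are horizontal and agree at $s$, so they are equal. Thus $\widehat{\cO}_{V_C,v}\to\widehat{\cO}_{S_C,s}$ kills $J$. Since the target is reduced, it also kills the ideal of $W$. As $S$ is smooth and connected, the closed subspace $f^{-1}(W^{\an})$ is all of $S$.
\end{proof}

\section{Abelian varieties with good reduction}\label{sec:good}

We begin by recording what we use about algebraic cycles.

\begin{thm}[OpenAI, Milne, Kahn]\label{thm:input}\leavevmode
\begin{enumerate}[\upshape(1)]
\item Every Hodge class on a complex CM abelian variety is algebraic.
\item Let $B_0$ be an abelian variety over $\F$. Rational and numerical equivalence agree on $B_0$, and $H^n(B_0,\Q(i))=0$ for $n\neq2i$. In particular $\CH^i(B_0)\otimes_\Q L$ injects into crystalline cohomology.
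\end{enumerate}
\end{thm}

Part (1) is \cite{OAI1}. By \cite{Mil} it implies the Tate conjecture for abelian varieties over finite fields, and (2) then follows from \cite{Kah}. The goal of this section is the following statement.

\begin{prop}\label{prop:good}
Let $K/L$ be finite, and let $B$ be an abelian scheme over $\cO_K$ with special fiber $B_0$. If the crystalline class of an element of $\CH^i(B_0)$ lies in $\Fil^iH^{2i}_{\dR}(B_K)$, then it is a Hodge class.
\end{prop}

\subsection{A reductive group}
We may assume that $B\neq0$. Put $H=H^1_{\crys}(B_0)[1/p]$, and regard $H^{\otimes2m}$ as a K\"unneth component of the cohomology of $B_0^{2m}$. Let $\cT^m\subset H^{\otimes2m}$ be the $\Q$-vector space of algebraic classes which lie in $\Fil^m$. The maps $\bigwedge^{2m}H\to H^{\otimes2m}\to\bigwedge^{2m}H$ are induced by correspondences over $\cO_K$. It therefore suffices to show that every $t\in\cT^m$ is a Hodge class on $B_K^{2m}$.

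A polarization of $B$ gives a nondegenerate alternating tensor $\psi\in\cT^1$. Let $c$ be the character by which $\mathrm{GSp}(H)$ acts on $\psi$, and put
\[
G=\{g\in\mathrm{GSp}(H): gt=c(g)^mt\text{ for all }m\geq 1\text{ and all }t\in\cT^m\}.
\]

\begin{lem}\label{lem:reductive}
The identity component $G^\circ$ is reductive.
\end{lem}

\begin{proof}
By Theorem \ref{thm:input} and \cite{Jan}, the motives of abelian varieties over $\F$ generate a Tannakian category, with the usual change of signs. Consider the pairs $(M,\Fil)$ formed by such a motive and a weakly admissible filtration on $M_{\crys}\otimes_LK$. Weakly admissible modules form a Tannakian category, so these pairs do too. One of them is $h=(h^1(B_0),\Fil)$.

The Rosati involution is positive, so the polarization is nondegenerate on every submotive of $h^1(B_0)$. Every subobject of $h$ is therefore complemented by its orthogonal. Hence $h$ is semisimple, and its Tannakian group $G'\subset\mathrm{GSp}(H)$ is reductive. Such a group is the stabilizer of its invariants in the spaces $H^{\otimes a}\otimes(H^\vee)^{\otimes m}$. For reasons of weight these invariants vanish unless $a=m$, and in that case $\psi$ identifies them with $\cT^m\otimes L$. Thus $G'=G$.
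\end{proof}

Put $V=H^1_{\text{\'et}}(B_{\bar K},\Q_p)$. Each $t\in\cT^m$ corresponds to a Galois invariant element of $V^{\otimes2m}(m)$. These elements define a subgroup $G_p\subset\mathrm{GSp}(V)$ which contains the Zariski closure $\Gamma$ of the Galois image. The group $\Gamma$ is connected, because a crystalline representation of $\Gal(\bar K/K)$ with finite image is trivial. By Steinberg's theorem, the \'etale and crystalline fiber functors on $\mathrm{Rep}(\Gamma)$ are isomorphic over $L$.

We fix such an isomorphism. It identifies $V\otimes L$ with $H$ and $G_{p,L}$ with $G$. The Frobenius becomes $\varphi=b\sigma$ with $b\in G^\circ(L)$, and the Hodge filtration is split by a cocharacter $\mu$ of $G^\circ_{\bar K}$.

\subsection{A rational torus}
Choose a model of $B_0$ over a finite field $\F_q$ over which all endomorphisms are defined, together with $\psi$ and finitely many tensors cutting out $G$. Its Frobenius endomorphism $\pi_0$ is a semisimple element of $G(L)$. After enlarging $q$, it lies in $G^\circ(L)$. By Tate's theorem \cite{Tat}, $\End(B_0)^{\mathrm{op}}\otimes L$ is the centralizer of $\pi_0$ in $\End(H)$.

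The $\Q$-group $(\End(B_0)^{\mathrm{op}}_\Q)^\times$ acts on the algebraic classes in $H^{\otimes2m}$. By Theorem \ref{thm:input}(2), the equations of $G$ define a $\Q$-subgroup $I$ of it such that $I_L$ is the centralizer of $\pi_0$ in $G$. Let $T\subset I$ be a maximal torus over $\Q$. Then $T_L$ is a maximal torus of $G$, and $\pi_0\in T(\Q)$.

The Newton cocharacter of $H$ is the element $\nu\in X_*(T)_\Q$ given by $\langle\chi,\nu\rangle=v(\chi(\pi_0))/v(q)$. The group $\Gal(\bar\Q_p/\Q_p)$ acts on $X_*(T)$ through a finite quotient $\Delta$, and it fixes $\nu$. Let $\Omega\subset X_*(T)$ be the set of $G^\circ$-conjugates of $\mu$ which factor through $T$. It is a single orbit of the Weyl group. The next lemma is a form of Mazur's inequality.

\begin{lem}\label{lem:convex}
The element $\nu$ is the $\Delta$-average of a rational convex combination of elements of $\Omega$.
\end{lem}

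\begin{proof}
The $\Delta$-averages of convex combinations of $\Omega$ form a rational polytope. If it does not contain $\nu$, there is a $\Delta$-invariant character $\chi$ with $\langle\chi,\nu\rangle>\langle\chi,\mu'\rangle$ for all $\mu'\in\Omega$. Let $U$ be the irreducible representation of $G^\circ_{\bar K}$ with extreme weight $\chi$.

Since $T(\Q_p)$ commutes with $b\sigma$, the Frobenius structures on $T_L$ and on $G^\circ_{p,L}$ differ by conjugation by $b$. They therefore induce the same Galois action on Weyl orbits of characters. So the isomorphism class of $U$ is Galois invariant, and a multiple of $U$ descends to a representation of $G_p^\circ$. This is a crystalline Galois representation. It has the slope $\langle\chi,\nu\rangle$, while its Hodge weights are at most $\max_{\mu'\in\Omega}\langle\chi,\mu'\rangle$. This contradicts weak admissibility.
\end{proof}

\begin{const}\label{const:F}
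Let $e$ be a common denominator of the coefficients in Lemma \ref{lem:convex}. Choose a finite Galois extension $F_p/\Q_p$ splitting $T$, with group $\Sigma$, such that the kernel of $\Sigma\to\Delta$ has order divisible by $e$. On each fiber of $\Sigma\to\Delta$, distribute elements of $\Omega$ in the proportions given by the lemma. This yields $\mu_\gamma\in\Omega$, for $\gamma\in\Sigma$, with
\begin{equation}\label{eq:average}
\frac1{|\Sigma|}\sum_{\gamma\in\Sigma}\gamma^{-1}\mu_\gamma=\nu.
\end{equation}
By weak approximation there is a totally real field $F$ with $F\otimes\Q_p=F_p$. We identify its embeddings into $\bar\Q_p$ with $\Sigma$. Put
\[
\tilde B_0=B_0\otimes\cO_F,\qquad\tilde H=H\otimes_\Q F,\qquad\tilde T=\Res_{F/\Q}T_F,\qquad\tilde G=\Res_{F_p/\Q_p}G^\circ_{p,F_p}.
\]
The trace form identifies $\tilde H$ with the first crystalline cohomology of $\tilde B_0$. Over $\bar K$ we have $\tilde H=\bigoplus_\gamma H_\gamma$, where each $H_\gamma$ is a copy of $H$. The tuple $\tilde\mu=(\mu_\gamma)$ is a cocharacter of $\tilde T$. The Galois action is $(\delta\tilde\mu)_\gamma=\delta\mu_{\delta^{-1}\gamma}$. So by \eqref{eq:average} the Galois average of $\tilde\mu$ is $\tilde\nu=(\nu,\dots,\nu)$, the Newton cocharacter of $\tilde H$.

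For $t\in\cT^m$ put $\tilde t=t\otimes e_m\in\tilde H^{\otimes2m}$, where $e_m\in F^{\otimes2m}$ is the idempotent belonging to the multiplication map $F^{\otimes2m}\to F$. This is an algebraic class. Over $\bar K$ it is the sum of the copies $t_\gamma\in H_\gamma^{\otimes2m}$ of $t$. The trace form of $F$ is positive definite, so a multiple of $\tilde\psi$ is the class of a polarization of $\tilde B_0$.

Let $\cF$ be the variety of $\tilde G$-conjugates of the Hodge filtration of $B\otimes\cO_F$, over a sufficiently large finite extension of $K$. A point of $\cF$ is a choice of a $G^\circ$-conjugate of the Hodge filtration on each $H_\gamma$. Hence $\tilde t\in\Fil^m$ at every point of $\cF$. Let $x\in\cF$ be the point given by $B\otimes\cO_F$, and let $x'\in\cF$ be the filtration split by $\tilde\mu$.
\end{const}

\subsection{The period domain}\label{ss:period}
Let $\mathcal M$ be the generic fiber of the Rapoport--Zink space of $\tilde B_0[p^\infty]$. Its period map to the Grassmannian of $\tilde H$ is \'etale. Two classical points with the same image are related by a quasi-isogeny compatible with the identifications with $\tilde H$ \cite[Propositions 5.17 and 5.37]{RZ}. The image is the admissible locus, where the associated modification of a vector bundle on the Fargues--Fontaine curve is trivial \cite[Section 6.2]{SW13}. Let $\cF^a\subset\cF^{\an}$ be the intersection with this locus, and let $\mathcal N\subset\mathcal M$ be its preimage. Then $\mathcal N$ is smooth, and $\mathcal N\to\cF^a$ is \'etale and surjective.

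\begin{lem}\label{lem:domain}
The space $\cF^a$ is connected and contains $x$ and $x'$.
\end{lem}

\begin{proof}
At $x$, the modification of the $\tilde G$-bundle attached to $b$ is trivial, by our choice of $b$. Its Kottwitz invariant is constant on $\cF$ and so vanishes everywhere. At a geometric point of $\cF^a$ its Newton point also vanishes, so it is the trivial $\tilde G$-bundle. Thus $\cF^a$ is the $p$-adic period domain of $(\tilde G,b,\mu)$. It is nonempty, which means that $b$ lies in Kottwitz's set for $\mu$ \cite[Proposition 24.1.2]{SW20}. Every such period domain is geometrically connected \cite[Theorem 1.1]{GL}.

By \cite{CF}, it remains to show that $x'$ is weakly admissible. We argue as in \cite[Proposition 1.21]{RZ}. The Harder--Narasimhan filtration of the filtered isocrystal at $x'$ is stable under $\tilde T(\Q_p)$, and hence under $\tilde T$. The determinant $\chi$ of $\tilde T$ on a $\tilde T$-stable subisocrystal is Galois invariant. So the Hodge degree $\langle\chi,\tilde\mu\rangle$ of such a subisocrystal equals its Newton degree $\langle\chi,\tilde\nu\rangle$. The Harder--Narasimhan filtration is therefore trivial, of degree zero.
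\end{proof}

We can cover $\mathcal N$ by connected affinoids $U$ whose map to $\mathcal M$ comes from a $p$-divisible group over $\cO(U)^\circ$. By the Serre--Tate theorem this gives a formal abelian scheme, quasi-isogenous to $\tilde B_0$ modulo $p$. Since $\tilde\psi\in\Fil^1$ on $U$, a multiple of the polarization lifts by Grothendieck--Messing theory, and the formal abelian scheme is algebraic. We obtain a family of abelian varieties $\mathcal B\to U$ with $\cH^1_{\dR}(\mathcal B/U)=\tilde H\otimes\cO_U$. The connection is trivial, and the filtration is given by the period map.

\begin{lem}\label{lem:cm}
Let $B'$ be the abelian variety at a classical point of $\mathcal N$ above $x'$. For every $t\in\cT^m$, the class $\tilde t$ is algebraic on $(B')^{2m}_{\bar K}$.
\end{lem}

\begin{proof}
The elements of $\tilde T(\Q)$ preserve the filtration $x'$, so they lift to quasi-isogenies of $B'$. Thus $\tilde T$ acts on the rational Hodge structure $H^1(B'(\C),\Q)$. Its weights on $\Fil^1$ pair to $1$ with $\tilde\mu$, and its weights on the quotient pair to $0$. The Hodge decomposition is $\tilde T$-stable, so it is the one defined by $\tilde\mu$.

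All the maps $c\circ\mu_\gamma$ are the identity. The Mumford--Tate group is therefore contained in the $\Q$-group $T_1=\{g\in\tilde T: c(g)\in\Gm\}$, and $B'$ has complex multiplication. The subspace of $H^1(B'(\C),\C)^{\otimes2m}$ on which $T_1$ acts by $c^m$ is rational and of type $(m,m)$. It contains $\tilde t=\sum_\gamma t_\gamma$.

By Theorem \ref{thm:input}(1), $\tilde t$ is a $C$-linear combination of classes of cycles on $(B')^{2m}$, which we may take to be defined over $\bar K$. These classes and $\tilde t$ are all algebraic on the special fiber. By Theorem \ref{thm:input}(2), the coefficients can be chosen in $\Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good}]
Fix $t\in\cT^m$. By Lemma \ref{lem:continuation}, on each affinoid $U$ as above, $\tilde t$ is a Hodge class either at all classical points or at none. The images of the affinoids of these two kinds form two open sets covering $\cF^a$. They have no classical point in common, because the abelian varieties above such a point are isogenous compatibly with $\tilde t$. They are therefore disjoint.

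By Lemmas \ref{lem:domain} and \ref{lem:cm}, $\tilde t=t\otimes e_m$ is a Hodge class at $x$. Since $e_m$ is rational and nonzero, $t$ is a Hodge class on $B_K^{2m}$.
\end{proof}

\section{Contracting the uniformization}\label{sec:bad}

Throughout this section $K$ is a finite extension of $\Q_p$ and $A$ is an abelian variety over $K$. We enlarge $K$ and replace $A$ by an isogenous variety whenever convenient. In particular, we assume that $A$ is principally polarized and has split semistable reduction. Let $\pi$ be a uniformizer.

\subsection{Period data}\label{ss:data}
We recall the uniformization theory of \cite[Chapter III]{FC} and \cite{BL}. There are a principally polarized abelian scheme $B$ over $\cO_K$, a lattice $\Lambda$ of rank $r$, a homomorphism $\kappa\colon\Lambda\to B(\cO_K)$, and a symmetric trivialization $\tau$ over $K$ of the biextension $(\kappa\times\kappa)^*\cP$. Here $\cP\to B\times B$ is the inverse of the Poincar\'e torsor. The form $Q=v_\pi(\tau)$ is positive definite.

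The map $\kappa$ defines an extension $J$ of $B$ by $\T=\Hom(\Lambda,\Gm)$, and $\tau$ defines a lift $u\colon\Lambda\to J(K)$ of $\kappa$. We have $A^{\an}=J^{\an}/u(\Lambda)$, and we write $A=A(\kappa,\tau)$. The same construction applies over a ring $R\cong\cO_K\langle t\rangle$ and produces a polarized abelian scheme over $R[1/p]$.

Restricting $\kappa$ and $\tau$ to a sublattice $\Lambda'$ of finite index gives new data, with extension $J'$. There are isogenies
\begin{equation}\label{eq:isogeny}
J^{\an}/\Lambda\longleftarrow J^{\an}/\Lambda'\longrightarrow(J')^{\an}/\Lambda'.
\end{equation}
We may therefore assume that $\Lambda$ has a $Q$-orthogonal basis, and we may replace $\Lambda$ by any multiple. Write $\tau=\pi^Q\sigma$, so that $\sigma(y,y')\in\cP(\cO_K)$.

\begin{lem}\label{lem:interpolate}
After replacing $\Lambda$ by a multiple, there exist, over $R=\cO_K\langle ps\rangle$, a homomorphism $\kappa_s\colon\Lambda\to B(R)$ which vanishes modulo $p$ and a symmetric trivialization $\sigma_s$ of $(\kappa_s\times\kappa_s)^*\cP$, such that
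\[
\kappa_n(y)=\kappa(ny),\qquad\sigma_n(y,y')=\sigma(ny,ny')\qquad\text{for all integers }n\geq0.
\]
\end{lem}

\begin{proof}
Let $\mathcal G$ be a smooth commutative group scheme over a $p$-complete flat $\Z_p$-algebra $R'$, and let $g\in\mathcal G(R')$ vanish modulo $p^2$. Then $t\cdot g=\exp(t\log g)$ is a point of $\mathcal G(R'\langle t\rangle)$. It vanishes modulo $p^2$, and its value at $t=n$ is $ng$.

Let $y,y'$ be basis elements of $\Lambda$. Since $\cO_K/p^2$ is finite, for $N$ sufficiently divisible the points $\kappa(Ny)$ and $\kappa(Ny')$ vanish modulo $p^2$, and $\sigma(Ny,Ny')$ reduces to the origin of $\cP$. We get $t_1\cdot\kappa(Ny)$ and $t_2\cdot\kappa(Ny')$. Using the first partial group law of $\cP$, we also get a point $t_1\cdot\sigma(Ny,Ny')$ over $\cO_K\langle t_1\rangle$. It still reduces to the origin, so we may multiply it by $t_2$ using the second group law. The result has the value $\sigma(n_1Ny,n_2Ny')$ at $(t_1,t_2)=(n_1,n_2)$.

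Put $t_1=t_2=ps$, replace $\Lambda$ by $pN\Lambda$, and extend from the basis by additivity. The required identities, including symmetry, hold at the integers $s=n$. These points are Zariski dense in $\Spec R$, so the identities hold over $R$.
\end{proof}

\begin{const}\label{const:family}
Let $D$ be the open disc $|s|<|p|^{-1}$. For $m\geq1$ let
\[
\cA^{(m)}=A(\kappa_s,\pi^{mQ}\sigma_s)\longrightarrow D,
\]
and put $\cA=\cA^{(1)}$. The fiber $\cA_1$ is $A$. The fiber $\cA_0$ is the product of $B_K$ and $r$ Tate curves whose parameters are powers of $\pi$. The identity of $B\times\T$ induces an isogeny
\[
\cA_0\longrightarrow B_K\times E^r,\qquad E=\Gm/\pi^\Z,
\]
and we use it to identify their motives. The form $Q$ does not vary with $s$, so the fibers $\cA_n$ need not be isogenous to $A$.
\end{const}

\begin{prop}\label{prop:constant}
For every $s\in D(K)$, the map $M(\cA_s)\to M(\cA)$ is an isomorphism in $\RigDA(K)$. The resulting isomorphism $M(\cA_1)\cong M(\cA_0)$ realizes to parallel transport for the Gauss--Manin connection.
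\end{prop}

\begin{proof}
Let $J_s$ be the extension defined by $\kappa_s$. It has a valuation map to $\Hom(\Lambda,\mathbb R)$, on which $\Lambda$ acts by translation through $Q$. Since $\kappa_s$ vanishes modulo $p$, the specialization map from $J_s^{\an}$ to $B_k$ is $\Lambda$-invariant.

Cover $B_k$ by finitely many affine opens, corresponding to formal opens $\mathfrak U$ of the completion of $B$. Subdivide the real torus $\Hom(\Lambda,\mathbb R)/\Lambda$ into finitely many small rational closed cubes. The preimages of a pair consisting of an open and a cube form a finite open covering of $\cA$. Finite intersections are disjoint unions of pieces of the same form, with the cube replaced by a face.

Over $\mathfrak U\times\mathrm{Spf}\,R$ the formal $\T$-torsor defined by $J_s$ is trivial, because it is trivial modulo $p$ and the base is affine. So each piece is isomorphic over $D$ to $\mathfrak U_K\times P\times D$, where $P$ is a product of closed annuli. The homotopy $(t,s)\mapsto ts$ contracts $D$. Hence the inclusion of the fiber over $s$ induces an isomorphism of motives on each piece, and the first claim follows by Mayer--Vietoris.

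The space $\cA$ is partially proper. By (M1), the restriction $H^*_{\dR}(\cA/K)\to H^*_{\dR}(\cA_s/K)$ is an isomorphism. A class on $\cA$ defines a horizontal section over $D$ with the given restrictions, which proves the second claim.
\end{proof}

\subsection{Scaling the Hodge filtration}\label{ss:scaling}
Put $\cH=\cH^1_{\dR}(\cA/D)$. We have
\[
H^1_{\dR}(E)=K\,\tfrac{dz}{z}\oplus\Hom(\pi^\Z,K).
\]
For $n\geq1$, let $w(n)$ be the automorphism of $\cH_0=H^1_{\dR}(B_K)\oplus H^1_{\dR}(E)^r$ which is the identity on the first summand and $\mathrm{diag}(n,n^{-1})$ on each copy of $H^1_{\dR}(E)$. Let $[n]\colon D\to D$ be the map $s\mapsto ns$.

\begin{prop}\label{prop:scaling}
For every $n\geq1$ there is a horizontal isomorphism $\theta_n\colon[n]^*\cH\to\cH$ which identifies the Hodge filtrations and equals $w(n)$ at $s=0$.
\end{prop}

\begin{proof}
We first show that $\cH^1_{\dR}(\cA^{(m)}/D)$, with its filtration and connection, does not depend on $m$. We use the de Rham realization of $1$-motives in the following form.

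Let $\mathcal G$ be an extension of an abelian scheme by a split torus over $R[1/p]$, and let $u\colon\Lambda\to\mathcal G$ be a homomorphism. Let $\cH(u)$ be the first $\Lambda$-equivariant relative de Rham cohomology of $\mathcal G$, pulled back to $D$. It carries a Gauss--Manin connection and is contravariant in $u$. The Hochschild--Serre spectral sequence gives an exact sequence
\begin{equation}\label{eq:ext}
0\to\Hom(\Lambda,\cO_D)\to\cH(u)\to\cH^1_{\dR}(\mathcal G)\to0.
\end{equation}
Indeed, translations act trivially on $\cH^1_{\dR}(\mathcal G)$. The differential to $H^2(\Lambda,\cO_D)$ vanishes, because multiplication by $2$ acts by $2$ on its source and by $4$ on its target. Let $\Fil^1\cH(u)$ be the subbundle of invariant $1$-forms on $\mathcal G$. The algebraic and analytic de Rham cohomology of $\mathcal G$ agree. So if $u$ is a period lattice, then $\cH(u)$ is the first de Rham cohomology of $\mathcal G^{\an}/\Lambda$, with its connection and Hodge filtration.

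Let $u\colon\Lambda\to J_s$ be the period lattice of $\cA$. That of $\cA^{(m)}$ is $uv$, where $v=\pi^{(m-1)Q}\colon\Lambda\to\T(K)$ is constant. Since $v$ is constant, the inclusion of invariant forms is a horizontal splitting $\varepsilon\colon\cH^1_{\dR}(\T)\to\cH(v)$ of \eqref{eq:ext}. Let $\rho\colon\cH(u)\to\cH^1_{\dR}(\T)$ be restriction to the torus.

Consider $(u,v)\colon\Lambda\to J_s\times\T$, with the projections $\pr_1,\pr_2$ and the multiplication $a\colon J_s\times\T\to J_s$. For $x\in\cH(u)$, the element $\pr_1^*x+\pr_2^*\varepsilon\rho(x)$ of $\cH(u,v)$ maps to $a^*\bar x$ in $\cH^1_{\dR}(J_s\times\T)$, where $\bar x$ is the image of $x$ in $\cH^1_{\dR}(J_s)$. By \eqref{eq:ext}, there is a unique $\iota_m(x)\in\cH(uv)$ with
\[
a^*\iota_m(x)=\pr_1^*x+\pr_2^*\varepsilon\rho(x).
\]
The map $\iota_m$ is horizontal, since $a^*$ is injective and all other maps in the formula are horizontal. It is the identity on the outer terms of \eqref{eq:ext} and on invariant forms. So it is a filtered isomorphism. At $s=0$ it is also the identity on the summand $H^1_{\dR}(B_K)$.

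Next, we have $\kappa_{ns}(y)=\kappa_s(ny)$ and $\sigma_{ns}(y,y')=\sigma_s(ny,ny')$, as one checks at integer values of $s$. The data of $[n]^*\cA^{(n^2)}$ are therefore those of $\cA$ restricted to $n\Lambda\cong\Lambda$. Hence \eqref{eq:isogeny} gives a quasi-isogeny $f$ from $\cA$ to $[n]^*\cA^{(n^2)}$ over $D$. It is the identity on $B$, the $n$-th power on $\T$, and multiplication by $n^{-1}$ on $\Lambda_\Q$. Then $\theta_n=f^*\circ[n]^*\iota_{n^2}$ has the required properties.
\end{proof}

Let $Z^b\subset H^{2b}_{\dR}(E^r)$ be the $\Q$-span of the products of $b$ divisor classes. The curve $E$ has no complex multiplication, so $Z^b\otimes K$ is the space of invariants of $\mathrm{SL}(H^1_{\dR}(E))$. Put
\[
P^i=\bigoplus\nolimits_bH^{2i-2b}_{\dR}(B_K)\otimes_\Q Z^b\subset H^{2i}_{\dR}(\cA_0).
\]

\begin{prop}\label{prop:stay}
Let $\alpha$ be a horizontal section of $\bigwedge^{2i}\cH$ with $\alpha_0\in P^i$. If $\alpha_1\in\Fil^i$, then $\alpha\in\Fil^i$ on all of $D$. In that case $\alpha_1$ is a Hodge class if and only if $\alpha_0$ is.
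\end{prop}

\begin{proof}
The operator $w(n)$ fixes $P^i$. The horizontal sections $\theta_n([n]^*\alpha)$ and $\alpha$ agree at $0$, so they are equal. Evaluating at $s=1$ shows that $\alpha_n\in\Fil^i$ for all $n\geq1$. The image of $\alpha$ modulo $\Fil^i$ thus has infinitely many zeros in the closed unit disc, and so it vanishes on $D$. The last claim is Lemma \ref{lem:continuation}.
\end{proof}

It remains to compute the rigid classes on the central fiber. Let $B_0=B_\F$.

\begin{prop}\label{prop:split}
The functor $\xi$ and the exterior product give an isomorphism
\[
\bigoplus\nolimits_b\CH^{i-b}(B_0)\otimes Z^b\xrightarrow{\ \sim\ }H^{2i}_{\an}((B\times E^r)_C,\Q(i)).
\]
In particular $\cl$ is injective on this group.
\end{prop}

\begin{proof}
We have $h(E^r)=\bigoplus_n\bigwedge^n(\cK^{\oplus r})[-n]$, with $\bigwedge^2\cK=\unit(-1)$ and $\bigwedge^3\cK=0$. Decomposing into Schur functors writes $h(E^r)$ as a sum of objects $\Sym^a\cK(-b)[-a-2b]$. The summands with $a=0$ add up to $\bigoplus_bZ^b\otimes\unit(-b)[-2b]$.

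We use (M4). The object underlying $\Sym^a\cK$ is $\bigoplus_{j=0}^a\unit(-j)$. For $j\geq 1$, the operator $N$ maps the $j$-th summand isomorphically to the twist of the $(j-1)$-st. So the fiber of $N$ is $\unit\oplus\unit(-a-1)[-1]$. Since $h(B_C)=(h(B_0),0)$, the summand of type $(a,b)$ contributes
\[
H^{2(i-b)-a}(B_0,\Q(i-b))\oplus H^{2(i-b-a-1)+a+1}(B_0,\Q(i-b-a-1)).
\]
By Theorem \ref{thm:input}(2), the second group always vanishes, and the first vanishes unless $a=0$. The same theorem gives the injectivity of $\cl$.
\end{proof}

\section{Hodge classes via rigid motives}\label{sec:main}

We can now prove the two halves of Theorem \ref{thm:A}.

\begin{thm}\label{thm:inclusion}
Let $X$ be of abelian type over a complete nonarchimedean extension $K$ of $\Q_p$. Every $\alpha\in\Rig^i(X)\cap\Fil^i$ is a Hodge class.
\end{thm}

\begin{proof}
Suppose first that $X=A$ is an abelian variety and that $K/\Q_p$ is finite. We may assume that $A=\cA_1$ as in Construction \ref{const:family}. By Proposition \ref{prop:constant}, $\alpha$ extends to a horizontal section whose value $\alpha_0$ is a rigid class. Choose a homogeneous basis $(z_j)$ of $\bigoplus_bZ^b$, with $z_j\in Z^{b_j}$. By Proposition \ref{prop:split},
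\begin{equation}\label{eq:decomp}
\alpha_0=\sum\nolimits_j\beta_j\otimes z_j,
\end{equation}
where each $\beta_j$ is the crystalline class of a cycle on $B_0$. In particular $\alpha_0\in P^i$, so $\alpha_0\in\Fil^i$ by Proposition \ref{prop:stay}. The decomposition of $h(E^r)$ is algebraic and hence compatible with the filtration, so $\beta_j\in\Fil^{i-b_j}$. By Proposition \ref{prop:good}, each $\beta_j$ is a Hodge class. Therefore $\alpha_0$ is a Hodge class, and so is $\alpha$, by Proposition \ref{prop:stay}.

Next let $A$ be an abelian variety over an arbitrary $K$, and write $\alpha=\cl(z)$. The ring $\cO_K$ is the filtered union of the finitely generated $\Z_p$-subalgebras $R$ for which $R[1/p]$ is smooth and $A$ extends to a polarized abelian scheme over $R[1/p]$. By (M3), for one such $R$ the class $z$ comes from $z_S\in H^{2i}_{\an}(A_S,\Q(i))$, where $S=\mathrm{Sp}\,\widehat R[1/p]$.

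The spaces $S$ and $A_S$ are quasi-compact opens in smooth algebraic varieties, and they inherit dagger structures. By (M1), the de Rham class of $z_S$ gives a horizontal section $\alpha_S$ of $\cH^{2i}_{\dR}(A_S/S)$. Its value at each point is the rigid class defined by $z_S$. In particular its value at the given $K$-point is $\alpha$.

Let $S'\subset S$ be the integral closed subspace defined by the kernel of $\cO(S)\to K$. The $K$-point lies over the generic point of $\Spec\cO(S')$. Hence $\alpha_S\in\Fil^i$ on $S'$, and the $K$-point lies in a connected smooth affinoid open $S''\subset S'$. By the first paragraph, $\alpha_S$ is a Hodge class at the classical points of $S''$. By Lemma \ref{lem:continuation}, $\alpha$ is a Hodge class.

Finally, let $X$ be of abelian type. After a finite extension, choose an injection $H^*_{\dR}(X)\to\bigoplus_jH^*_{\dR}(A_j)$ induced by correspondences. The components of the image of $\alpha$ are rigid classes in the Hodge filtration, so they are Hodge classes. For every complex embedding, the injection is defined over $\Q$ in Betti cohomology. Therefore $\alpha$ is rational.
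\end{proof}

\begin{thm}\label{thm:converse}
Let $X$ be of abelian type over a finite extension $K$ of $\Q_p$. Every $\alpha\in\Hdg^i(X)$ is a rigid class.
\end{thm}

\begin{proof}
We may enlarge $K$. By (M3) it even suffices to show that $\alpha$ is rigid over $C$. The transposes of the given correspondences define a surjection $\bigoplus_jH^*(A_j)\to H^*(X)$. Polarizable Hodge structures are semisimple, so $\alpha$ lifts to Hodge classes on the $A_j$, and these are defined over $\bar K$ \cite{Del}. We may therefore assume that $X=\cA_1$.

By Andr\'e's theorem \cite{An96}, $\alpha$ is motivated over $\bar K$. That is, it is obtained from algebraic classes on smooth projective varieties by cup products, pushforwards, and inverses of hard Lefschetz isomorphisms. After enlarging $K$, all these operations are compatible with the Hyodo--Kato realization of (M5). So $\alpha$ lies in Hyodo--Kato cohomology and satisfies $\varphi\alpha=p^i\alpha$ and $N\alpha=0$. By Proposition \ref{prop:constant}, the same holds for its parallel transport $\alpha_0$.

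Consider a summand $H^{j}(B)\otimes\Sym^aH^1(E)(-b)$ of $H^{2i}(\cA_0)$, so that $j+a+2b=2i$. The kernel of $N$ on it is pure of Frobenius weight $j+2b=2i-a$. Hence $\alpha_0$ has no component with $a>0$, which means that $\alpha_0\in P^i$. By Proposition \ref{prop:stay}, $\alpha_0$ is a Hodge class. It thus has the form \eqref{eq:decomp}, where each $\beta_j$ is a Hodge class on $B_K$.

We claim that a Hodge class $\beta$ on $B_K$ is the crystalline class of an element of $\CH^*(B_0)$. For abelian varieties defined over $\bar\Q$ with good reduction, this is proved in \cite{OAI2}. In general, choose a level structure prime to $p$. As in the proof of Lemma \ref{lem:continuation}, the pair $(B_K,\beta)$ lies on a component of the locus of Hodge classes, which is defined over $\bar\Q$. Lift it to a resolution of this component, and take a small polydisc around the lift. On this polydisc the special fiber is constant and the tautological class is horizontal, so it is given by a single crystalline class. The polydisc contains a $\bar\Q$-point, and the claim follows.

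By Proposition \ref{prop:split}, $\alpha_0$ is rigid over $C$. By Proposition \ref{prop:constant}, so is $\alpha$.
\end{proof}

\section{Algebraization}\label{sec:alg}

We return to a discretely valued field $K$ and a regular proper flat $\cO_K$-scheme $\cX$, with generic fiber $X$ of abelian type. When $\cX$ is projective and semistable and $k$ is perfect, Proposition \ref{prop:hk} and \cite[Theorem B]{BLMP} show that the classes satisfying \eqref{eq:hodgecond} are those which lift to $K_0^{\cts}(\cX;\Q)$.

\begin{thm}\label{thm:B2}
Let $\mathcal S\subset K_0(\cX_k;\Q)$ be the subspace of classes satisfying \eqref{eq:hodgecond}.
\begin{enumerate}[\upshape(1)]
\item We have $\ch(\mathcal S)\subset\bigoplus_i\Hdg^i(X)$, with equality if $K/\Q_p$ is finite.
\item If $X$ satisfies the Hodge conjecture, then $\ch(\mathcal S)$ is the image of $K_0(\cX;\Q)$ under the de Rham Chern character.
\item The varieties listed in Theorem \ref{thm:B} are of abelian type and satisfy the Hodge conjecture.
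\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{prop:model}, $\ch(\mathcal S)=\bigoplus_i\Rig^i(X)\cap\Fil^i$. So (1) follows from Theorem \ref{thm:A}.

For (2), a Chern character from $\cX$ lies in $\ch(\mathcal S)$ by Construction \ref{const:ch}. Conversely, let $x\in\mathcal S$. By (1) and the hypothesis, $\ch(x)$ is the class of a cycle over a finite Galois extension of $K$. After averaging, it is the class of a cycle on $X$, and hence the Chern character of an element of $K_0(X;\Q)$. This element extends to $\cX$ because $\cX$ is regular.

Both assertions of (3) can be checked on a complex model of $X$, since the cycles and abelian varieties involved can then be specialized to the algebraic closure of a field of definition. For a K3 surface, the transcendental cohomology embeds into the cohomology of an abelian variety by an algebraic correspondence \cite{OAI3}. The rest of the cohomology is detected by pairing with algebraic classes. The Hodge conjecture for products of K3 surfaces is \cite{OAI4}. The homological motive of a variety of generalized Kummer type lies in the tensor category generated by an abelian fourfold, and all its powers satisfy the Hodge conjecture \cite{FF,WW}. The Hodge conjecture for abelian varieties of dimension at most five is due to Markman \cite{Mar1,Mar2}, building on \cite{MZ}.
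\end{proof}

\begin{thm}\label{thm:C2}
Assume that $K/\Q_p$ is finite and that $X$ satisfies the Hodge conjecture. Assume also that the Chow motive of $X_{\bar K}$ is a summand of a sum of Tate twists of motives of abelian varieties. Then $\mathcal S$ is the image of $K_0(\cX;\Q)\to K_0(\cX_k;\Q)$.
\end{thm}

\begin{proof}
We first show that $\cl$ is injective on $H^{2i}_{\an}(X,\Q(i))$. This group injects into the corresponding group over any finite extension, by Galois descent, and hence into the group over $C$, by (M3). By the hypothesis on the Chow motive, we may assume that $X$ is an abelian variety. Propositions \ref{prop:constant} and \ref{prop:split} then give the injectivity.

The image of $K_0(\cX;\Q)$ is contained in $\mathcal S$ by Construction \ref{const:ch}. Conversely, let $x\in\mathcal S$. By Theorem \ref{thm:B2} there is $y\in K_0(\cX;\Q)$ with $\ch(x-y|_{\cX_k})=0$. By injectivity, $\spe(x-y|_{\cX_k})=0$. Proposition \ref{prop:model} shows that $x-y|_{\cX_k}$ lifts to $K_0(\cX;\Q)$, and therefore so does $x$.
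\end{proof}

\end{document}
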